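\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Gr}{\mathcal G}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\FSym}{\operatorname{FSym}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title[Non-uniform growth without torsion]{Finitely presented torsion-free groups of non-uniform exponential growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every finitely generated torsion-free acylindrically hyperbolic group can be given non-uniform exponential growth by adding finitely many relations, while remaining torsion-free and acylindrically hyperbolic. In particular, there is a group of non-uniform exponential growth which is finitely presented, torsion-free, acylindrically hyperbolic and has property~(T).
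\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results and background}
For a finite set or tuple $S$ in a group, let $S^{\le n}$ be the set of products of at most $n$ elements of $S\cup S^{-1}$. The (logarithmic) \textit{growth rate} of $S$ is
$$
\omega(S):=\lim_{n\to\infty}\frac{\log\sharp S^{\le n}}{n}=\inf_{n\ge 1}\frac{\log\sharp S^{\le n}}{n}.
$$
It does not increase under homomorphisms. A finitely generated group has \textit{uniform exponential growth} if the growth rates of its finite generating sets are bounded away from $0$. It has \textit{non-uniform exponential growth} if they are positive with infimum $0$. Gromov \cite{Gro81} asked whether the second case occurs, and Wilson \cite{Wil04} showed that it does.

Negative curvature is a main source of uniform growth. Uniformity was proved for non-elementary hyperbolic groups by Koubi \cite{Kou98} and for relatively hyperbolic groups by Xie \cite{Xie07}. Extending work of Arzhantseva--Lysenok \cite{AL06}, Cui--Jiang--Yang \cite{CJY} showed that in a relatively hyperbolic group $G$ one has $\omega(S)\ge\kappa(G)\log\sharp S$ whenever $S$ generates a non-elementary subgroup. Abbott--Ng--Spriano \cite{ANS24} treated the virtually torsion-free hierarchically hyperbolic groups which are acylindrically hyperbolic.

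Two long-standing forms of Gromov's question were recently settled by Sauer and Schesler \cite{SS26}. They proved that Thompson's group $V$, which is finitely presented, has non-uniform exponential growth. They also obtained an acylindrically hyperbolic example, as a common quotient of infinitely many groups $\operatorname{Aut}(F_n)$. Both examples are generated by elements of finite order. The first is not acylindrically hyperbolic, and the second is defined by infinitely many relations. This leaves open whether uniformity follows from any two of the following three conditions: finite presentability, absence of torsion, and acylindrical hyperbolicity.

We show that it does not follow even from all three. Recall that non-elementary relatively hyperbolic groups are acylindrically hyperbolic \cite{Osi16}, so the next theorem applies to the torsion-free ones.

\begin{thm}\label{mainthm}
Let $G$ be a finitely generated torsion-free acylindrically hyperbolic group. Then there is a finite subset $\mathcal R\subset G$ such that $\bar G=G/\langle\!\langle\mathcal R\rangle\!\rangle$ has the following properties.
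\begin{enumerate}
\item $\bar G$ is torsion-free and acylindrically hyperbolic.
\item For every $n\ge1$, it has a generating set $S_n$ with $\sharp S_n\le 12$ and $\omega(S_n)<1/n$.
\end{enumerate}
Moreover, $G\to\bar G$ can be made injective on any prescribed finite subset.
\end{thm}

Acylindrically hyperbolic groups contain non-abelian free subgroups, so $\bar G$ has non-uniform exponential growth. Taking for $G$ a torsion-free cocompact lattice in $\operatorname{Sp}(2,1)$, we obtain the following.

\begin{thm}\label{mainthm2}
There exists a finitely presented, torsion-free, acylindrically hyperbolic group with property (T) which has non-uniform exponential growth.
\end{thm}

To our knowledge, no group of non-uniform exponential growth in the literature satisfies two of the three conditions above.

\begin{rem}
By \cite[Theorem 1.2]{CJY}, every homomorphism from $\bar G$ to a non-elementary relatively hyperbolic group has elementary image. So the quotient in Theorem \ref{mainthm} can never be made relatively hyperbolic, even when $G$ is free.
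\end{rem}

Hull \cite{Hul16} proved that a countable torsion-free acylindrically hyperbolic group has an infinite torsion-free quotient with two conjugacy classes. An infinite group with property (T) is non-amenable, hence of exponential growth. Theorem \ref{mainthm2} therefore gives:

\begin{cor}
There exists a finitely generated torsion-free simple group of non-uniform exponential growth. It can be chosen with property (T) and with exactly two conjugacy classes.
\end{cor}

\begin{rem}
Our construction passes through groups containing free abelian subgroups of arbitrarily large rank, and gives no bound on the cohomological dimension. It therefore does not answer the question in \cite{SS26} about examples of finite virtual cohomological dimension. Nor does it decide whether torsion-free hyperbolic groups have a common lower bound on their growth rates.
\end{rem}

\subsection{Connection with other works}
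As in \cite{BE15,SS26}, the source of slow growth is the estimate of Bartholdi--Erschler \cite{BE12} on inverted orbits of the first Grigorchuk group. We first use it to find generating sets of small growth rate in groups $\Gamma=A\rtimes Q$, where $A$ is a right-angled Artin group and $Q$ is a large finite symmetric group (Proposition \ref{SlowProp}). This step adapts the method of \cite{SS26}; in particular, the use of the two ends of a finite Schreier graph is taken from there.

The main difficulty is to remove the torsion of $Q$. A fibre product with a Bieberbach group would do so without changing the growth rate. However, it creates an infinite abelian normal subgroup, which must die in any torsion-free acylindrically hyperbolic quotient. We spread the lattice of the Bieberbach group over an infinite coset space $\Gamma/H$ instead, using the Magnus embedding \cite{Mag39}. The subgroup $H$ is large enough for the growth rate to stay small, and yet it meets a distant conjugate trivially (Lemma \ref{ThinLem}). This makes room for one more generator, which does not normalize the abelian subgroup (Proposition \ref{TorsionFreeProp}).

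The second difficulty is to combine infinitely many such groups using finitely many relations. The common quotient theorem of Minasyan--Osin \cite{MO19}, used in \cite{SS26}, requires infinitely many. We glue the coset spaces so that the extra generator needs only one orbit of commutation relations, and apply Higman's embedding theorem to everything else (Lemma \ref{GlueLem}). For a different use of Higman's theorem to produce finitely presented groups with exotic properties, see \cite{CK26}. The outcome is a finitely presented graph-wreath product, in the sense of \cite{KM16}, in which subgroups of arbitrarily slow growth all contain one fixed free subgroup. Hull's small cancellation theorem \cite{Hul16} then makes this free subgroup surject.

\textbf{Structure of the paper.} Section \ref{PrelimSection} collects the results that we quote and a criterion for WPD elements. The groups $\Gamma$ are built in Section \ref{SlowSection}, and their torsion is removed in Section \ref{TorsionSection}. Theorem \ref{mainthm} is proved in Section \ref{ProofSection}.

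\section{Preliminary}\label{PrelimSection}

All actions are on the left, and $[k]=\{1,\dots,k\}$. If a group $P$ acts on a set $Y$, then $\Z^k\wr_YP$ denotes $(\bigoplus_Y\Z^k)\rtimes P$. The \textit{lamp part} of an element is its component in $\bigoplus_Y\Z^k$.

\subsection{Growth and inverted orbits}

\begin{lem}\label{LocalLem}
Let $T,T'$ be tuples of the same length in two groups, and let $R\ge1$. Suppose that every word of length at most $2R$ which is trivial on $T$ is trivial on $T'$. Then $\omega(T')\le\frac1R\log\sharp T^{\le R}$.
\end{lem}
\begin{proof}
Two words of length at most $R$ that agree on $T$ also agree on $T'$. Hence $\sharp (T')^{\le R}\le\sharp T^{\le R}$.
\end{proof}

The first Grigorchuk group $\Gr$ acts on the tree of finite binary words. It is generated by four involutions: $a$ changes the first letter, and $b=(a,c)$, $c=(a,d)$, $d=(1,b)$ in the usual wreath notation. The action is transitive on every level. Let $\rho=111\cdots$ and $X=\Gr\rho$. The generators $b,c,d$ fix $\rho$. The set $X$ is infinite, and its points are sequences with finitely many zeros.

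The \textit{inverted orbit} of a word $s_1\cdots s_n$ over $\{a,b,c,d\}$ is $\{s_1\cdots s_i\rho:0\le i\le n\}$.

\begin{thm}[{\cite{Bar98}, \cite[Section 4]{BE12}}]\label{BEThm}
There are $c_0>0$ and $\alpha<1$ such that, for all $n\ge1$, the words of length at most $n$ represent at most $\exp(c_0n^\alpha)$ elements of $\Gr$ and have at most $\exp(c_0n^\alpha)$ distinct inverted orbits, each of cardinality at most $c_0n^\alpha$.
\end{thm}

Write $\FSym$ for the group of finitely supported permutations. Let
$$
M_k\le\Big(\FSym(X\times[k])\times\bigoplus_X\Z^k\Big)\rtimes\Gr
$$
be the subgroup generated by $\Gr$, by $\Sym(\{\rho,a\rho\}\times[k])$ and by the copy of $\Z^k$ at $\rho$. The following consequence is essentially contained in \cite{BE12}.

\begin{cor}\label{SubexpCor}
The groups $M_k$ and $\Z\wr_X\Gr$ have subexponential growth.
\end{cor}
\begin{proof}
Take a word of length at most $n$ in the above generators of $M_k$, using a basis for $\Z^k$. Replace each letter outside $\Gr$ by $aa$, and let $O$ be the inverted orbit of the result. Then $\sharp O\le m:=\lceil c_0(2n)^\alpha\rceil$. The original word represents $(\tau,\phi)g$, where $g\in\Gr$ has length at most $n$, the permutation $\tau$ is supported in $O\times[k]$, and $\phi$ is supported in $O$ with entries of absolute value at most $n$. There are at most $e^{2m}(km)!\,(2n+1)^{km}=e^{o(n)}$ such elements. Finally, $\Z\wr_X\Gr$ is a subgroup of $M_1$.
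\end{proof}

\subsection{Right-angled Artin groups}
Let $Y$ be a simplicial graph, possibly infinite. The group $A(Y)$ is generated by the vertices of $Y$, subject to the relations that adjacent vertices commute. For sets of vertices we have $\langle Y_1\rangle\cap\langle Y_2\rangle=\langle Y_1\cap Y_2\rangle$. We write $\lk x$ for the set of neighbours of $x$.

The group $A(Y)$ is torsion-free, and its Cayley graph is the $1$-skeleton of a CAT(0) cube complex. If $P$ acts on $Y$, then $A(Y)\rtimes P$ acts on this complex, with $P$ fixing the vertex $1$. We use the following standard facts; see for instance \cite{BC12}.
\begin{itemize}
\item A path is geodesic if and only if it crosses no hyperplane twice.
\item The hyperplane dual to an edge $(g,gx)$, $x\in Y$, has \textit{label} $x$. Its dual edges are the edges $(gk,gkx)$ with $k\in\langle\lk x\rangle$, and their endpoints form its \textit{carrier}. Its stabilizer in $A(Y)$ is $g\langle\lk x\rangle g^{-1}$.
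\item Crossing hyperplanes have adjacent labels.
\end{itemize}

A positive word $x_1\cdots x_L$ is \textit{rigid} if $x_i$ and $x_{i+1}$ are never adjacent in $Y$; they may be equal. Consider a path labelled by a rigid word, and let $J_i$ be the hyperplane dual to its $i$-th edge. The path is geodesic because the word is positive. Consecutive hyperplanes do not cross. Hence the half-spaces $J_i^+$ containing the end of the path are nested:
\begin{equation}\label{NestedEQ}
J_1^+\supsetneq J_2^+\supsetneq\cdots\supsetneq J_L^+.
\end{equation}

\begin{lem}\label{StabLem}
If no vertex of $Y$ is adjacent to all of $x_1,\dots,x_L$, then only the identity of $A(Y)$ stabilizes each of $J_1,\dots,J_L$.
\end{lem}
\begin{proof}
Let $h$ stabilize each $J_i$, and let $g_i$ be the initial vertex of the $i$-th edge. Then $k_i=g_i^{-1}hg_i$ lies in $\langle\lk x_i\rangle$, so $k_{i+1}=x_i^{-1}k_ix_i=k_i$. Thus $k_1\in\bigcap_i\langle\lk x_i\rangle=\{1\}$.
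\end{proof}

\begin{defn}
Let $C$ be a subgroup of a group $P$, and let $B\subset P$ be a finite symmetric set containing $1$. The \textit{coset graph} $Y(P,C,B)$ has vertex set $P/C$, with $gC$ joined to $gbC$ for all $g\in P$ and $b\in B\setminus C$. For $v\in P$, the quadruple $(P,C,B,v)$ is \textit{separated} if
$$
v\notin CBCBC\qquad\text{and}\qquad C\cap vCv^{-1}=\{1\}.
$$
Equivalently, the vertices $C$ and $vC$ are at distance at least $3$, and only the identity fixes both.
\end{defn}

Recall that a loxodromic isometry $g$ of a hyperbolic space is \textit{WPD} if, for a point $o$ and every $r$, there is $k$ such that only finitely many elements of the acting group move both $o$ and $g^ko$ by at most $r$. The next lemma is an instance of the familiar criterion by strongly separated hyperplanes \cite{BC12,Gen19}. We include a proof because our complexes need not be finite-dimensional.

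\begin{lem}\label{WPDLem}
Let $(P,C,B,v)$ be separated, with coset graph $Y$. Let $y,y'$ be the generators of $A(Y)$ given by the vertices $C,vC$. Then $yy'$ is a loxodromic WPD element for an action of $A(Y)\rtimes P$ on a hyperbolic space.
\end{lem}
\begin{proof}
We use the contact graph. Its vertices are the hyperplanes, and two of them are adjacent if their carriers meet. It is quasi-isometric to a tree \cite{Hag14}.

Let $J_i$, $i\in\Z$, be the hyperplanes along the line through $1$ labelled $\cdots yy'yy'\cdots$. They are nested as in (\ref{NestedEQ}), and $yy'J_i=J_{i+2}$. Since $y$ and $y'$ have no common neighbour, no hyperplane crosses two consecutive $J_i$. By nesting, no hyperplane crosses any two of them.

Give a vertex \textit{height} $i$ if it lies in $J_i^+\setminus J_{i+1}^+$. On each carrier the height varies by at most one. The least height on the carrier is therefore a $1$-Lipschitz function on the contact graph. Its value at $J_i$ is $i-1$, so $yy'$ is loxodromic.

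Fix an integer $r\ge0$, and vertices $z,z'$ in the carriers of $J_0,J_{2r+4}$. Suppose that $h$ moves both hyperplanes by at most $r$. Then $hz$ has height at most $r$, and $hz'$ has height at least $r+3$. So $h^{-1}J_{r+1}$ and $h^{-1}J_{r+2}$ are among the finitely many hyperplanes separating $z$ from $z'$. These two hyperplanes determine $h$. Indeed, if an element stabilizes $J_{r+1}$ and $J_{r+2}$, then its image in $P$ fixes their labels $y,y'$ and is trivial. The element itself is then trivial by Lemma \ref{StabLem}.
\end{proof}

\subsection{Quotients and embeddings}

\begin{thm}[Hull]\label{HullThm}
\leavevmode
\begin{enumerate}
\item Let $W$ be a finitely generated torsion-free group. Let $L\le W$ be a subgroup which is not virtually cyclic and contains a loxodromic WPD element for an action of $W$ on a hyperbolic space. Then, by adding finitely many relations to $W$, one obtains a torsion-free acylindrically hyperbolic group onto which $L$ surjects.
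\item Let $G_1,G_2$ be finitely generated torsion-free acylindrically hyperbolic groups. Then, by adding finitely many relations to $G_1*G_2$, one obtains a torsion-free acylindrically hyperbolic group onto which both factors surject. The map from $G_1$ can be made injective on a given finite set.
\end{enumerate}
\end{thm}

In (1), the subgroup $L$ is suitable in the sense of \cite{Hul16} by \cite[Theorems 1.1 and 1.4]{Osi16}, and \cite[Theorem 7.1]{Hul16} is applied to a finite generating set of $W$. Part (2) is \cite[Corollary 7.4]{Hul16}, which is deduced from the same theorem. Torsion-freeness is given by \cite[Theorem 7.1(e)]{Hul16}. The finiteness of the set of relations comes from the proof, which adds one relation for each generator to be absorbed; see also \cite{FF26}.

A \textit{recursive presentation} has countably many generators and a recursively enumerable set of relations. We use the following form of Higman's theorem \cite{Hig61}.

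\begin{thm}[{\cite[Theorem 2.2]{Chi14}}]\label{HigmanThm}
A torsion-free group with a recursive presentation embeds in a finitely presented torsion-free group, in such a way that the images of the generators are computable.
\end{thm}

The last fact that we need is classical.

\begin{lem}\label{MagnusLem}
Let $q_1,\dots,q_k$ generate a group $Q$, and let $e_1,\dots,e_k$ be the basis of the copy of $\Z^k$ at $1\in Q$. Then $\langle e_1q_1,\dots,e_kq_k\rangle\le\Z^k\wr_QQ$ is torsion-free.
\end{lem}
\begin{proof}
Write $Q=F_k/N$. By \cite{Mag39}, the subgroup is isomorphic to $F_k/[N,N]$. Suppose that a positive power of $g\in F_k$ lies in $[N,N]$. The free group $L=\langle N,g\rangle$ has torsion-free abelianization, so $g\in[L,L]$. Since $L/N$ is cyclic, we get $g\in N$. Thus $L=N$ and $g\in[N,N]$.
\end{proof}

\section{Virtually Artin groups of slow growth}\label{SlowSection}

The goal of this section is to build virtually torsion-free groups of small growth rate which act on $X$ through many independent coordinates.

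Let $I$ be a finite set with $\sharp I\ge4$. Let $A=A_I$ be the right-angled Artin group with generators
$$
x_{i,p}\quad(i\in[4],\ p\in I)\qquad\text{and}\qquad t_{pq}=t_{qp}\quad(p\ne q\in I).
$$
Their \textit{supports} are $\{p\}$ and $\{p,q\}$, and two generators are adjacent exactly when their supports are disjoint. Put
$$
Q=\Sym(I),\qquad\Gamma=\Gamma_I=A\rtimes Q.
$$

For $N\ge1$, let $I_N=\{0,1\}^N\times[6]$, with $\Gr$ acting on the first coordinate. Set $\rho_N=1^N$ and $\eta_N=1^{N-1}0$. Let $S(N)$ be the $11$-tuple in $\Gamma_{I_N}$ consisting of
\begin{itemize}
\item the permutations of $I_N$ induced by $a,b,c,d$;
\item two generators of $\Sym(\{\rho_N,a\rho_N\}\times[6])$, chosen in the same way for all $N$;
\item the four generators $x_{i,(\eta_N,i)}$, $i\in[4]$, and the generator $t_{(\eta_N,5)(\eta_N,6)}$.
\end{itemize}

\begin{prop}\label{SlowProp}
The tuple $S(N)$ generates $\Gamma_{I_N}$, and $\omega(S(N))\to0$ as $N\to\infty$.
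\end{prop}
\begin{proof}
Call two points of $I_N$ equivalent if they are equal or their transposition lies in $\langle S(N)\rangle$. This is a $\Gr$-invariant equivalence relation. The class of $(\rho_N,1)$ contains $\{\rho_N,a\rho_N\}\times[6]$, so it is preserved by $a,b,c,d$. By level transitivity it equals $I_N$. Hence $\langle S(N)\rangle$ contains $Q$, and then all the generators of $A$.

Let $T$ be the corresponding tuple in $M_6$. It consists of $a,b,c,d$, the two matching generators of $\Sym(\{\rho,a\rho\}\times[6])$, and five basis vectors at $\rho$. By Lemma \ref{LocalLem} and Corollary \ref{SubexpCor}, it suffices to show that a word $r$ which is trivial on $T$ is trivial on $S(N)$ for all large $N$. In the free group, write
$$
r=\Big(\prod_jg_jz_jg_j^{-1}\Big)g,
$$
where $g_j,g$ are words in $a,b,c,d$, and each $z_j$ is one of the other seven letters or its inverse. Then $g=1$ in $\Gr$. Call $g_jz_jg_j^{-1}$ a \textit{permutation factor} or an \textit{Artin factor}, according to the type of $z_j$. In $M_6$, the factors of each type have trivial product.

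If $h\in\Gr$ fixes $\rho$, then it fixes $\rho_N$ and its sibling $\eta_N$. If $h$ moves $\rho$, then it moves $1^{N-1}$ for large $N$, and so $h\eta_N\notin\{\rho_N,\eta_N\}$. Hence for large $N$ and all $i,j$,
$$
g_i\eta_N=g_j\eta_N\iff g_i\rho=g_j\rho,\qquad\quad g_i\eta_N\notin\{g_j\rho_N,\,g_ja\rho_N\}.
$$
Now evaluate the factors on $S(N)$. By the second assertion, the permutation factors commute with the Artin factors. The generators of $A$ that occur as Artin factors are pairwise equal or disjointly supported. By the first assertion they cancel just as in $M_6$. Finally, for large $N$ the truncation $X\to\{0,1\}^N$ is injective on the finite set of points $g_j\rho$, $g_ja\rho$. So the permutation factors have trivial product too.
\end{proof}

Let $F$ be the free group on $x_1,\dots,x_4$. It acts on $X$ by sending these generators to $a,b,c,d$; let $F_\rho$ be the stabilizer of $\rho$. For $p\in I$, let $\pi_p:A\to F$ send $x_{i,p}$ to $x_i$ and all other generators to $1$. Note that
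\begin{equation}\label{EquivEQ}
\pi_{qp}(qhq^{-1})=\pi_p(h)\qquad(q\in Q,\ h\in A).
\end{equation}
Fix $o\in I$ and put
$$
K=\pi_o^{-1}(F_\rho)\le A.
$$
Lamps placed on $\Gamma/K$ do not affect growth rates.

\begin{lem}\label{LampLem}
Let $T$ be a finite tuple in $\Z^k\wr_{\Gamma/K}\Gamma$, and let $\bar T$ be its image in $\Gamma$. Then $\omega(T)=\omega(\bar T)$.
\end{lem}
\begin{proof}
The maps $\pi_p$ induce a surjection $\Gamma\to\Gr^I\rtimes Q$ whose kernel lies in $K$. So the wreath product embeds in $\Gamma\times E$, where $E=\Z^k\wr_{\Gamma/K}(\Gr^I\rtimes Q)$. By (\ref{EquivEQ}), the set $\Gamma/K$ is a union of $\sharp Q$ orbits of $\Gr^I$. Each is a copy of $X$ on which $\Gr^I$ acts through one coordinate. Therefore the finite index subgroup $\Z^k\wr_{\Gamma/K}\Gr^I$ of $E$ embeds in $\Gr^I\times(\Z\wr_X\Gr)^{k\sharp Q}$. By Corollary \ref{SubexpCor}, the finitely generated group $E$ has subexponential growth, and the lemma follows.
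\end{proof}

\section{Removing torsion}\label{TorsionSection}

\subsection{Separating finitely generated subgroups}
The group $K$ contains an infinite normal subgroup of $\Gamma$, so it belongs to no separated quadruple. Its finitely generated subgroups behave quite differently.

\begin{lem}\label{ThinLem}
Let $H\le K$ be finitely generated, and let $D\subset\Gamma$ be a finite symmetric set containing $1$. Then there is $w\in A$ such that $(\Gamma,H,D,w)$ is separated.
\end{lem}
\begin{proof}
We work in the cube complex of $A$, on which $\Gamma$ acts. Let $\ell$ be the largest distance by which an element of $D$ moves the vertex $1$. Since $H$ is finitely generated, there is a finite set $U_0\subset A$ containing $1$ such that any two points of $H$ are joined by a path with vertices in $HU_0$. By an \textit{$H$-path} we mean a $\Gamma$-translate of a path with vertices in $HU_0$.

Put $U=\pi_o(U_0)$. The set $U^{-1}F_\rho U$ is a finite union of cosets of subgroups of infinite index. By Neumann's lemma \cite{Neu54}, there is
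$$
f\in F\setminus U^{-1}F_\rho U.
$$
This condition depends only on the image of $f$ in $\Gr$, where the generators are involutions. We may thus take for $f$ a positive word of length greater than $\ell$. Let $f(p)$ be the same word in the letters $x_{i,p}$.

Enumerate $I=\{p_1,\dots,p_m\}$, and put $t_j=t_{p_jp_{j+1}}$ with indices modulo $m$. Define
$$
\beta=t_0\,f(p_1)\,t_1\,f(p_2)\cdots t_{m-1}\,f(p_m)\,t_m,\qquad w=\beta^3\,t_{p_1p_3}\,\beta^3.
$$
Consecutive letters of $w$ have intersecting supports, so $w$ is rigid. Since $m\ge4$, the letter $t_{p_1p_3}$ occurs in $w$ exactly once. Let $J_1,\dots,J_L$ be the hyperplanes along the path from $1$ to $w$. The hyperplanes belonging to one of the six copies of $\beta$ form a \textit{block}.

\begin{claim}
No $H$-path, and no path of length at most $\ell$, crosses every hyperplane of a block.
\end{claim}
\begin{proof}[Proof of the Claim]
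The second case holds because a block has more than $\ell$ hyperplanes. Consider an $H$-path which is a translate by an element of $Aq$, $q\in Q$, and put $p=qo$. Since $\pi_o(H)\le F_\rho$, equation (\ref{EquivEQ}) gives
$$
\pi_p(g^{-1}g')\in U^{-1}F_\rho U
$$
for any two of its vertices $g,g'$. In $\beta$, the subword $f(p)$ stands between two letters $t_{j-1},t_j$ whose supports contain $p$. The map $\pi_p$ kills these letters and their links. So it is constant on the carrier of each of the two corresponding hyperplanes. If the path crossed both, it would have vertices $g,g'$ with $\pi_p(g^{-1}g')=f$, contrary to the choice of $f$.
\end{proof}

Suppose that $w\in HDHDH$. Then $1$ is joined to $w$ by a concatenation of five pieces: three $H$-paths and two paths of length at most $\ell$. By (\ref{NestedEQ}), the index of the piece that first crosses $J_i$ is a non-decreasing function of $i$. By the Claim, it increases within each of the six blocks. This is impossible, so $w\notin HDHDH$.

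Now let $h\in H\cap wHw^{-1}$, so that $hw\in wH$. There are $H$-paths from $1$ to $h$ and from $w$ to $hw$. Call an index $i$ \textit{inner} if $J_i$ belongs to neither the first nor the last block. By the Claim and (\ref{NestedEQ}), these two paths cross no $J_i$ with $i$ inner. So for inner $i$ we have $h\notin J_i^+$ and $hw\in J_i^+$.

The half-spaces containing $hw$ but not $h$ are exactly $hJ_1^+\supsetneq\dots\supsetneq hJ_L^+$. No half-space lies strictly between $J_i^+$ and $J_{i+1}^+$, since these hyperplanes are dual to consecutive edges. Hence there is an integer $s$ with $J_i=hJ_{i+s}$ for all inner $i$. The element $h\in A$ preserves labels, and the label $t_{p_1p_3}$ occurs only once. So $s=0$.

Thus $h$ stabilizes every $J_i$ with $i$ inner. The supports of their labels cover $I$, so these labels have no common neighbour. Lemma \ref{StabLem} gives $h=1$.
\end{proof}

\subsection{Twisting the generators}

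\begin{prop}\label{TorsionFreeProp}
For every $n\ge1$ there is a separated quadruple $(P_n,C_n,B_n,v_n)$ with the following properties.
\begin{enumerate}
\item $P_n$ is torsion-free and is generated by an $11$-tuple $\Sigma_n$ of elements of $B_n$.
\item Let $\varphi:P_n\to W$ be a homomorphism. Suppose that $y\in W$ commutes with $\varphi(C_n)$ and with $\varphi(b)y\varphi(b)^{-1}$ for all $b\in B_n$. Then the $12$-tuple $(\varphi(\Sigma_n),y)$ has growth rate less than $1/n$.
\item There is an algorithm which, given $n$, enumerates the relations of $P_n$. It also outputs a word for $v_n$, a finite list of words generating $C_n$, and a finite list of words representing exactly the elements of $B_n\setminus C_n$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Gamma=\Gamma_{I_N}$ and $S=S(N)=(s_1,\dots,s_{11})$. In a wreath product over a coset space, we write $e_i$ for the basis vectors at the trivial coset. Consider the tuple
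$$
T=(e_1s_1,\dots,e_{11}s_{11},e_{12})\quad\text{in}\quad\Z^{12}\wr_{\Gamma/K}\Gamma.
$$
By Lemma \ref{LampLem}, $\omega(T)=\omega(S)$. By Proposition \ref{SlowProp}, we can choose $N$ and $R$ so that
\begin{equation}\label{ChoiceEQ}
(\sharp T^{\le R})^n<2^R.
\end{equation}
Put $D=S^{\le2R}$ and $H=\langle D\cap K\rangle$, and let $w$ be given by Lemma \ref{ThinLem}. We now replace $K$ by $H$, and define
$$
\Sigma=(e_1s_1,\dots,e_{11}s_{11}),\qquad P=\langle\Sigma\rangle\le\Z^{11}\wr_{\Gamma/H}\Gamma.
$$
The projection $P\to\Gamma$, $g\mapsto\bar g$, is onto. Choose $v\in P$ with $\bar v=w$, and put
$$
B=\Sigma^{\le2R},\qquad C=\langle b\in B:\bar b\in K\rangle.
$$
The images of $B$ and $C$ in $\Gamma$ are $D$ and $H$. We show that these data have the required properties, omitting the subscript $n$.

\medskip
\noindent\textbf{Separation.} Since $w\notin HDHDH$, we have $v\notin CBCBC$. Let $z\in C\cap vCv^{-1}$. Then $\bar z\in H\cap wHw^{-1}=\{1\}$, so $z$ is a finitely supported function on $\Gamma/H$.

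The lamp part of a word in $\Sigma^{\pm1}$ is supported on the cosets $\bar g'H$, where $g'$ runs over its prefixes. So the lamp part of an element of $B$ is supported in $DH/H$. It follows that the lamp part of an element of $C$ is supported in $HDH/H$. Conjugation by $v$ acts on $\bigoplus_{\Gamma/H}\Z^{11}$ as translation by $w$. Hence $z$ is supported in both $HDH/H$ and $wHDH/H$. These sets are disjoint because $w\notin HDHDH$, so $z=1$.

\medskip
\noindent\textbf{Proof of (1).} Summation over the fibres of $\Gamma/H\to\Gamma/A=Q$ defines a homomorphism $P\to\Z^{11}\wr_QQ$. Its image is torsion-free by Lemma \ref{MagnusLem}. Its kernel lies in the torsion-free group $\Z^{11}\wr_{\Gamma/H}A$. Hence $P$ is torsion-free.

\medskip
\noindent\textbf{Proof of (2).} Let $r$ be a word of length at most $2R$ which is trivial on $T$. Denote its twelfth letter by $y$, and write in the free group
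$$
r=\Big(\prod_jg_jy^{\epsilon_j}g_j^{-1}\Big)g,\qquad\epsilon_j=\pm1.
$$
Here $g$ is obtained from $r$ by deleting $y^{\pm1}$, and the $g_j$ are prefixes of $g$. We evaluate $g$ and its prefixes in $P$. Any two prefixes $g',g''$ satisfy $g'^{-1}g''\in B$. Therefore
\begin{equation}\label{CosetEQ}
\bar g'K=\bar g''K\iff\bar g'H=\bar g''H\iff g'C=g''C.
\end{equation}

Since $r$ is trivial on $T$, we have $\bar g=1$, and the lamp part of $g$ sums to zero on each fibre of $\Gamma/H\to\Gamma/K$. By (\ref{CosetEQ}), its support meets each fibre at most once. So $g=1$ in $P$.

The elements $\varphi(g_j)y\varphi(g_j)^{-1}$ commute pairwise, because $g_i^{-1}g_j\in B$. By (\ref{CosetEQ}), each of them depends only on the coset $\bar g_jK$. The vanishing of the twelfth lamp coordinate of $r$ on $T$ says that the $\epsilon_j$ sum to zero for each such coset. Hence $r$ is trivial on $(\varphi(\Sigma),y)$. Lemma \ref{LocalLem} and (\ref{ChoiceEQ}) now give (2).

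\medskip
\noindent\textbf{Proof of (3).} The word problem of $\Gamma_{I_N}$ is solvable uniformly in $N$, and the action of $F$ on $X$ is computable. So membership in $K$ is decidable and $\sharp T^{\le R}$ is computable. A pair $(N,R)$ satisfying (\ref{ChoiceEQ}) can therefore be found by search. The same holds for the word $f$ in the proof of Lemma \ref{ThinLem}, and then for a word in $S^{\pm1}$ representing $w$. We use this word to define $v$. An element $b\in B$ lies in $C$ exactly when $\bar b\in K$, which gives the two lists.

Finally, a word is trivial in $P$ if and only if it is trivial in $\Gamma$ and its lamp contributions cancel in pairs. The latter is witnessed by finitely many equalities of cosets of $H$. Such equalities are recursively enumerable, since $H$ has an explicit finite generating set.
\end{proof}

\section{Proof of Theorem \ref{mainthm}}\label{ProofSection}

We first combine the quadruples of Proposition \ref{TorsionFreeProp} into a single one.

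\begin{lem}\label{GlueLem}
There is a separated quadruple $(\Lambda,C,\{1,u^{\pm1}\},v)$, with $\Lambda$ finitely presented and torsion-free and $C$ finitely generated, together with homomorphisms $\varphi_n:P_n\to\Lambda$ such that for every $n$,
\begin{equation}\label{GlueEQ}
\varphi_n(C_n)\subset C,\qquad\varphi_n(B_n)\subset C\cup CuC,\qquad\varphi_n(v_n)\in vC.
\end{equation}
\end{lem}
\begin{proof}
We first build a recursively presented quadruple, and then enlarge it.

\medskip
\noindent\textbf{Gluing the coset graphs.} Let $E_n$ be the finite list for $B_n\setminus C_n$, together with $v_n$. Give $e\in E_n$ the \textit{type} $i(e)=2$ if $e=v_n$, and $i(e)=1$ otherwise. Let $\Lambda_0$ be the free product of all the $P_n$ and of a free group with basis $\{h_e:e\in\bigsqcup_nE_n\}$. It is torsion-free, and it has a recursive presentation by Proposition \ref{TorsionFreeProp}(3).

Let $Y_n=P_n/C_n$, with base point $y_n=C_n$ and with the metric of the coset graph truncated at $3$. Let $\Delta=\{z_0,z_1,z_2\}$, with $d(z_0,z_1)=1$ and $d(z_0,z_2)=d(z_1,z_2)=3$. Thus $d(y_n,ey_n)=d(z_0,z_{i(e)})$ for every $e\in E_n$.

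Our \textit{pieces} are the copies $gY_n\subset\Lambda_0/C_n$ of $Y_n$, one for each coset $gP_n$, and disjoint copies $g\Delta$ of $\Delta$, one for each $g\in\Lambda_0$. For each pair $(g,e)$ with $g\in\Lambda_0$ and $e\in E_n$, make the identifications
\begin{equation}\label{IdentEQ}
gy_n=gh_ez_0,\qquad gey_n=gh_ez_{i(e)}.
\end{equation}
Let $Z$ be the resulting $\Lambda_0$-set.

The pieces are the vertices of a graph $\mathcal F$, with an edge from $gY_n$ to $gh_e\Delta$ for each pair $(g,e)$. This graph is a forest. Indeed, $\Lambda_0$ is the fundamental group of a graph of groups with a trivial central vertex group, joined to each vertex group $P_n$ by $\sharp E_n+1$ edges with trivial edge groups. One obtains $\mathcal F$ from the Bass--Serre tree by deleting the edges that lie over a spanning tree.

When two metric spaces are glued along a common finite subspace, both embed isometrically. By induction over finite subtrees of $\mathcal F$, each piece embeds isometrically in $Z$ for the chain metric, which is $\Lambda_0$-invariant and may take the value $\infty$. Moreover, the pieces containing a given point form a subtree of $\mathcal F$. Along each edge of this subtree, the point is one of the two points glued.

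Let $C_0$ be the stabilizer of $z_0\in Z$. It is recursively enumerable, because so is the equivalence relation defining $Z$. By (\ref{IdentEQ}), we have $h_e^{-1}eh_ez_0=z_{i(e)}$. Both types occur, since $B_1$ generates $P_1\ne C_1$. So there are $u,v\in\Lambda_0$ with $uz_0=z_1$ and $vz_0=z_2$.

Put $k_n=h_{v_n}$ and $\varphi_n(g)=k_n^{-1}gk_n$. Since $y_n=k_nz_0$, the group $\varphi_n(C_n)$ fixes $z_0$, and $\varphi_n(v_n)z_0=z_2$. If $e\in E_n$ has type $1$, then
$$
(z_0,\varphi_n(e)z_0)=k_n^{-1}(y_n,ey_n)=k_n^{-1}h_e(z_0,z_1),
$$
so $\varphi_n(e)\in C_0uC_0$. Thus (\ref{GlueEQ}) holds with $C_0$ in place of $C$.

\begin{claim}
The quadruple $(\Lambda_0,C_0,\{1,u^{\pm1}\},v)$ is separated.
\end{claim}
\begin{proof}[Proof of the Claim]
The first condition holds because $C_0$ fixes $z_0$, the elements $u^{\pm1}$ move it by $1$, and $v$ moves it by $3$.

For the second, let $\mathcal T\subset\mathcal F$ be the subtree of pieces containing both $z_0$ and $z_2$. Each edge of $\mathcal T$ glues exactly the pair $\{z_0,z_2\}$, so it has type $2$. The setwise stabilizer of $\{y_n,v_ny_n\}$ in $P_n$ has order at most $2$ by separation. It is therefore trivial, as $P_n$ is torsion-free. Hence distinct edges of type $2$ at a piece $gY_n$ glue distinct pairs. It follows that every vertex of $\mathcal T$ of the form $gY_n$ is a leaf. So $\Delta$ is the only vertex of $\mathcal T$ of the form $g\Delta$. If $g$ fixes $z_0$ and $z_2$, then $g\Delta\in\mathcal T$, and therefore $g=1$.
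\end{proof}

\noindent\textbf{Making the data finite.} By Theorem \ref{HigmanThm}, there is a computable embedding $\iota$ of $\Lambda_0$ in a finitely presented torsion-free group $C$. Form the amalgam
$$
\Lambda_1=\Lambda_0*_{C_0=\iota(C_0)}C.
$$
It is torsion-free and recursively presented. Applying Theorem \ref{HigmanThm} again, we embed $\Lambda_1$ in a finitely presented torsion-free group $\Lambda$. Clearly (\ref{GlueEQ}) holds. It remains to check separation, which can be done inside $\Lambda_1$.

In the Bass--Serre tree of the amalgam, let $\lambda$ and $\zeta$ be the adjacent vertices with stabilizers $\Lambda_0$ and $C$. The neighbours of $\lambda$ form the $\Lambda_0$-set $\Lambda_0/C_0$, in which $\zeta$, $u\zeta$, $v\zeta$ are distinct. An element of $C\cap vCv^{-1}$ fixes $\zeta$ and $v\zeta$, and hence their midpoint $\lambda$. So it lies in $C_0\cap vC_0v^{-1}=\{1\}$.

The edges of the coset graph of $\Lambda_1$ are the pairs $\{g\zeta,gu\zeta\}$. Such a pair is at distance $2$ in the tree, with midpoint $g\lambda$. So if both its vertices are neighbours of $\lambda$, then $g\in\Lambda_0$. Moreover, a vertex of the tree at distance $2$ from both $\zeta$ and $v\zeta$ is a neighbour of $\lambda$. Consequently, a path of length at most $2$ from $\zeta$ to $v\zeta$ in the coset graph of $\Lambda_1$ would lie in the coset graph of $\Lambda_0$. The Claim excludes this.
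\end{proof}

We now finish the proof of Theorem \ref{mainthm}. Let $Y$ be the coset graph of the quadruple in Lemma \ref{GlueLem}, and put
$$
W=A(Y)\rtimes\Lambda.
$$
This group is torsion-free, since $A(Y)$ and $\Lambda$ are. Let $y$ be the generator given by the vertex $C$, and let $c_1,\dots,c_k$ generate $C$. Then
$$
W=\big\langle\Lambda,\,y\ \big|\ [y,c_1],\dots,[y,c_k],\ [y,uyu^{-1}]\big\rangle.
$$
Indeed, the first $k$ relations define the semidirect product of the free group on $\Lambda/C$ with $\Lambda$. The conjugates of the last one are the edge relations of $A(Y)$. Hence $W$ is finitely presented.

Put $y'=vyv^{-1}$ and $L=\langle y,y'\rangle$. The vertices $y,y'$ are distinct and not adjacent, so $L$ is free of rank two. By Lemma \ref{WPDLem}, it contains a loxodromic WPD element of $W$.

Consider the $12$-tuples $T_n=(\varphi_n(\Sigma_n),y)$ in $W$. By (\ref{GlueEQ}), the element $y$ commutes with $\varphi_n(C_n)$ and with its conjugates under $\varphi_n(B_n)$. So Proposition \ref{TorsionFreeProp}(2) applies. Also $\varphi_n(v_n)y\varphi_n(v_n)^{-1}=y'$. Therefore
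$$
\omega(T_n)<1/n\qquad\text{and}\qquad L\le\langle T_n\rangle\qquad\text{for all }n\ge1.
$$

By Theorem \ref{HullThm}(1), $W$ has a finitely presented, torsion-free, acylindrically hyperbolic quotient $\bar W$ onto which $L$ surjects. The image of every $T_n$ generates $\bar W$.

Apply Theorem \ref{HullThm}(2) to $G$ and $\bar W$. We obtain a torsion-free acylindrically hyperbolic common quotient $\bar G$, with $G\to\bar G$ injective on the prescribed finite set. It is obtained from $G$ by adding finitely many generators and relations. Since $G$ surjects, the added generators can be eliminated, so $\bar G=G/\langle\!\langle\mathcal R\rangle\!\rangle$ with $\mathcal R$ finite. The image $S_n$ of $T_n$ generates $\bar G$, and $\omega(S_n)\le\omega(T_n)<1/n$. This proves Theorem \ref{mainthm}. \qed

\begin{thebibliography}{99}

\bibitem{ANS24} C.~Abbott, T.~Ng and D.~Spriano, \emph{Hierarchically hyperbolic groups and uniform exponential growth}, Math. Z. \textbf{306} (2024).

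\bibitem{AL06} G.~Arzhantseva and I.~Lysenok, \emph{A lower bound on the growth of word hyperbolic groups}, J. London Math. Soc. \textbf{73} (2006), 109--125.

\bibitem{Bar98} L.~Bartholdi, \emph{The growth of Grigorchuk's torsion group}, Internat. Math. Res. Notices (1998), no.~20, 1049--1054.

\bibitem{BE12} L.~Bartholdi and A.~Erschler, \emph{Growth of permutational extensions}, Invent. Math. \textbf{189} (2012), 431--455.

\bibitem{BE15} L.~Bartholdi and A.~Erschler, \emph{Ordering the space of finitely generated groups}, Ann. Inst. Fourier \textbf{65} (2015), 2091--2144.

\bibitem{BC12} J.~Behrstock and R.~Charney, \emph{Divergence and quasimorphisms of right-angled Artin groups}, Math. Ann. \textbf{352} (2012), 339--356.

\bibitem{CK26} I.~Chatterji and M.~Kassabov, \emph{Examples of finitely presented groups with strong fixed point properties and property (T)}, arXiv:2601.22907.

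\bibitem{Chi14} M.~Chiodo, \emph{On torsion in finitely presented groups}, Groups Complex. Cryptol. \textbf{6} (2014), 1--8.

\bibitem{CJY} Y.~Cui, Y.~Jiang and W.~Yang, \emph{Lower bound on growth of non-elementary subgroups in relatively hyperbolic groups}, arXiv:2103.02304.

\bibitem{FF26} F.~Fournier-Facio, \emph{A torsion-free non-sofic group}, arXiv:2608.02025.

\bibitem{Gen19} A.~Genevois, \emph{Hyperbolicities in CAT(0) cube complexes}, Enseign. Math. \textbf{65} (2019), 33--100.

\bibitem{Gro81} M.~Gromov, \emph{Structures m\'etriques pour les vari\'et\'es riemanniennes}, edited by J.~Lafontaine and P.~Pansu, CEDIC, Paris, 1981.

\bibitem{Hag14} M.~Hagen, \emph{Weak hyperbolicity of cube complexes and quasi-arboreal groups}, J. Topol. \textbf{7} (2014), 385--418.

\bibitem{Hig61} G.~Higman, \emph{Subgroups of finitely presented groups}, Proc. Roy. Soc. London Ser. A \textbf{262} (1961), 455--475.

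\bibitem{Hul16} M.~Hull, \emph{Small cancellation in acylindrically hyperbolic groups}, Groups Geom. Dyn. \textbf{10} (2016), 1077--1119.

\bibitem{Kou98} M.~Koubi, \emph{Croissance uniforme dans les groupes hyperboliques}, Ann. Inst. Fourier \textbf{48} (1998), 1441--1453.

\bibitem{KM16} P.~Kropholler and A.~Martino, \emph{Graph-wreath products and finiteness conditions}, J. Pure Appl. Algebra \textbf{220} (2016), 422--434.

\bibitem{Mag39} W.~Magnus, \emph{On a theorem of Marshall Hall}, Ann. of Math. \textbf{40} (1939), 764--768.

\bibitem{MO19} A.~Minasyan and D.~Osin, \emph{Acylindrically hyperbolic groups with exotic properties}, J. Algebra \textbf{522} (2019), 218--235.

\bibitem{Neu54} B.~H.~Neumann, \emph{Groups covered by permutable subsets}, J. London Math. Soc. \textbf{29} (1954), 236--248.

\bibitem{Osi16} D.~Osin, \emph{Acylindrically hyperbolic groups}, Trans. Amer. Math. Soc. \textbf{368} (2016), 851--888.

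\bibitem{SS26} R.~Sauer and E.~Schesler, \emph{Non-uniform exponential growth and the decay of growth rates in growing dimensions}, arXiv:2605.30163.

\bibitem{Wil04} J.~S.~Wilson, \emph{On exponential growth and uniformly exponential growth for groups}, Invent. Math. \textbf{155} (2004), 287--303.

\bibitem{Xie07} X.~Xie, \emph{Growth of relatively hyperbolic groups}, Proc. Amer. Math. Soc. \textbf{135} (2007), 695--704.

\end{thebibliography}
\end{document}
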